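\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[vlined,algoruled,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{\bf Computing Maximal $2$-Connected Subgraphs of Directed Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximal $2$-edge- and $2$-vertex-connected subgraphs of a directed graph are the simplest fault-tolerant refinements of its strongly connected components. For graphs with $m$ edges and $n$ vertices, the best known bounds for computing them are $O(n^2)$ [Henzinger et al., ICALP 2015] and $O(m^{3/2})$ [Chechik et al., SODA 2017]. We give Las Vegas algorithms for both problems with expected running time $m^{1+o(1)}$.

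The approach extends to higher connectivity. For every $k$, we compute the maximal $k$-edge-connected subgraphs in expected time $k\,m^{1+o(1)}$ and, with high probability, the maximal $k$-vertex-connected subgraphs in expected time $k^3m^{1+o(1)}$. For constant $k\ge3$ the previous bounds were $\widetilde O(\min\{m^{3/2},n^2\})$ and $\widetilde O(mn)$, respectively. We also maintain the maximal $k$-edge-connected subgraphs under edge deletions in expected total time $k\,m^{1+o(1)}$.
\end{abstract}

\section{Introduction}
A single small cut of a directed graph can be found in near-linear time. Removing it may create new small cuts, however, and this can happen $\Omega(n)$ times in succession. We show that the whole sequence of removals can be carried out in almost-linear time.

\smallskip\noindent\textbf{Problem definition and related concepts.}
Throughout, $G=(V,E)$ is a digraph with $m$ edges and $n$ vertices, without loops or isolated vertices, and $k\ge2$ is an integer.

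\emph{Edge connectivity.}
A digraph with at least two vertices is \emph{$k$-edge-connected} if it is strongly connected after the deletion of any set of fewer than $k$ edges. Parallel edges are allowed. The \emph{maximal $k$-edge-connected subgraphs} of $G$ are the inclusion-wise maximal induced subgraphs with this property. They are vertex-disjoint.

\emph{Vertex connectivity.}
A digraph with at least $k+1$ vertices is \emph{$k$-vertex-connected} if it is strongly connected after the deletion of any set of fewer than $k$ vertices. Here we discard parallel edges. Two maximal $k$-vertex-connected subgraphs may share up to $k-1$ vertices.

These subgraphs differ from the $k$-connected \emph{components}, whose vertices may be connected by paths that leave the component.

\smallskip\noindent\textbf{Our results.}
We obtain the following expected running times. The earlier bounds are listed for constant $k$.
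\begin{center}
\begin{tabular}{llll}
\hline
Maximal subgraphs & Earlier bound & This paper & \\
\hline
$2$-edge-connected & $O(\min\{m^{3/2},n^2\})$ \cite{CHILP,HKL} & $m^{1+o(1)}$ & Theorem~\ref{th:edge}\\
$2$-vertex-connected & $O(\min\{m^{3/2},n^2\})$ \cite{CHILP,HKL} & $m^{1+o(1)}$ & Theorem~\ref{th:vertex}\\
$k$-edge-connected & $\widetilde O(\min\{m^{3/2},n^2\})$ \cite{CHILP,FNSYY,HKL} & $k\,m^{1+o(1)}$ & Theorem~\ref{th:edge}\\
$k$-vertex-connected & $\widetilde O(mn)$ \cite{FNSYY,Makino} & $k^3m^{1+o(1)}$ & Theorem~\ref{th:vertex}\\
\hline
\end{tabular}
\end{center}
For $k=m^{o(1)}$ these bounds are optimal up to subpolynomial factors. The first three algorithms always return the correct answer, and the fourth does so with high probability. Theorem~\ref{th:dec} extends the bound for edge connectivity to graphs undergoing edge deletions. All our algorithms are randomized; we do not improve the deterministic bounds.

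\smallskip\noindent\textbf{Related work.}
\emph{Edge-connected subgraphs in digraphs.}
Removing one cut at a time with Gabow's algorithm~\cite{Gabow} takes $\widetilde O(kmn)$ time. Henzinger, Krinninger, and Loitzenbauer~\cite{HKL} achieved $O(n^2)$ for $k=2$. Chechik, Hansen, Italiano, Loitzenbauer, and Parotsidis~\cite{CHILP} achieved $O(m^{3/2})$ by searching for small cuts locally. Both results extend to constant $k$ with an extra logarithmic factor. Forster et al.~\cite{FNSYY} used randomization to make the dependence on $k$ in the latter result polynomial, but the term $m^{3/2}$ remained.

\emph{Vertex-connected subgraphs in digraphs.}
For $k=2$, the bounds of \cite{CHILP,HKL} are the same as for edge connectivity. For larger constant $k$, the algorithm of~\cite{HKL} takes $O(n^3)$ time, and Makino's scheme~\cite{Makino} with the vertex cut algorithm of~\cite{FNSYY} takes $\widetilde O(mn)$ time.

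\emph{Neighboring problems.}
In undirected graphs the case $k=2$ takes linear time~\cite{Tarjan}, and Saranurak and Yuan~\cite{SY} find the maximal $k$-edge-connected subgraphs in almost-linear time for $k=\log^{o(1)}n$. For the $k$-edge-connected components of digraphs see \cite{GILP,GKKPP}. Georgiadis et al.~\cite{GHIKP} support $2$-connectivity queries under edge deletions in total time $O(mn\log n)$. Strongly connected components can be maintained under deletions in near-linear expected time~\cite{BPW} and in almost-linear deterministic time~\cite{Dual}. One minimum cut of a digraph can now be approximated~\cite{Quanrud}, and even computed exactly~\cite{FLSW}, in almost-linear time.

\smallskip\noindent\textbf{Key Ideas.}
The algorithm of~\cite{CHILP} pays $O(\nu)$ per deleted edge to look for a set of volume at most $\nu$ with few outgoing edges. It pays $O(m)$ for each of $O(m/\nu)$ rounds that deal with larger sets. We instead sample $\widetilde O(m/\nu)$ terminals for every scale $\nu$. We then watch each terminal during the \emph{entire} deletion sequence at an amortized cost of $k\nu\,m^{o(1)}$.

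Our starting point for this is the static \emph{shrink-wrapping} technique of Quanrud~\cite{Quanrud}. He connects every vertex to a root with capacity proportional to its degree. One flow computation then confines the small cuts of a set of terminals to a region whose size is proportional to their number, and he recurses on the two halves of the terminal set. We show how to maintain such regions under deletions. We keep vertex potentials that are nearly optimal on each edge separately, and let the region consist of the vertices whose potential has ever been high. A charging argument shows that this region stays small. A ball-growing argument shows that it contains the \emph{exact} optimal cut of every relevant terminal, although the potentials are only approximate.

The potentials are updated with the min-ratio cut data structure of van den Brand et al.~\cite{Dual}, who introduced dual descent for decremental flow problems. Our descent closely follows the black-box use of this structure by Li~\cite{Li}, with a two-sided, capacitated variant of his energy function. See \cite{CLMW,LW} for other such uses.

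A second difficulty is that the sets we remove depend on the sampled terminals, so later cuts might avoid the sample. We use $O(\log m)$ independent tiers of samples and consult a tier only if all lower tiers are silent. Because our cuts are exact optima, each of them is described by $O(\log m)$ bits. A union bound over descriptions, of the kind used in adaptive data analysis~\cite{DFHPRR}, shows that each tier handles about half or more of the removals that reach it. Only $\widetilde O(k)$ removals pass all tiers, and for these we can afford a global cut computation.

\smallskip\noindent\textbf{Outline.}
Section~\ref{sec:prelim} states the known results that we use. Section~\ref{sec:detect} develops the data structure that watches the terminals. Sections~\ref{sec:edge} and~\ref{sec:vertex} treat edge and vertex connectivity, and Section~\ref{sec:dec} treats edge deletions.

\section{Preliminaries}\label{sec:prelim}
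We write $G[S]$ for the subgraph induced by $S$, $e(S,S')$ for the number of edges from $S$ to $S'$, and $d^+(S)$ for the number of edges leaving $S$. The degree of a vertex counts both incoming and outgoing edges. Functions on vertices or edges are extended to sets by summation. We put $x_+=\max\{x,0\}$, and $\log$ is the binary logarithm.

Our main tool is \cite[Definition~5.2 and Theorem~5.4]{Dual}, with the scaling of weights described in \cite[Section~2.1]{Li}. Here $\partial C$ is the set of edges with exactly one end in $C$.

\begin{fact}[Min-ratio cuts]\label{f:ratio}
Consider an undirected multigraph with $O(B)$ vertices and edges, edge weights $w_e>0$, and a vertex vector $g$ of sum zero, where $w_e$, $1/w_e$, and $|g_v|$ are $B^{O(1)}$. There is an $\alpha=B^{o(1)}$, $\alpha\ge1$, such that for every threshold $\varepsilon\in(0,1)$ a deterministic data structure does the following.
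\begin{enumerate}[(a)]
\item It stores a vertex vector $y$ implicitly. It supports inserting and deleting an edge, transferring an amount between two entries of $g$, and reading an entry of $y$.
\item It maintains numbers $\gamma\le0$ and $\omega>0$ and an implicit vertex set $C$ with
\[
g(C)=\gamma,\qquad w(\partial C)\le\omega,\qquad
\frac{\gamma}{\omega}\le\frac1\alpha\,\min_{C':\,w(\partial C')>0}\frac{g(C')}{w(\partial C')}.
\]
\item For $0<\eta\le1/\omega$, the operation $\mathrm{Toggle}(\eta)$ adds $\eta$ to $y$ on $C$. It returns a list that includes every edge $e=\{a,b\}$ for which $w_e(y_a-y_b)$ has changed by at least $\varepsilon$ since $e$ was inserted or last returned. The first $j$ toggles return at most $jB^{o(1)}/\varepsilon$ edges.
\end{enumerate}
Initialization takes $B^{1+o(1)}$ time. Each operation and each returned edge costs amortized time $B^{o(1)}$.
\end{fact}

\begin{fact}[Flows and cuts]\label{f:cuts}
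The following can be done in a digraph with $m$ edges.
\begin{enumerate}[(a)]
\item Compute a maximum flow for polynomially bounded integer capacities, deterministically in time $m^{1+o(1)}$~\cite{Flow}.
\item Find a cut with fewer than $k$ edges or decide that there is none, deterministically in time $O(km\log m)$~\cite{Gabow}.
\item Find a global minimum edge cut with probability at least $1/2$, in time $m^{1+o(1)}$ \cite[Theorem~1.1]{FLSW}.
\item Find a vertex whose deletion destroys strong connectivity or decide that there is none, deterministically in time $O(m)$~\cite{ILS}.
\item Find a $(1+\varepsilon)$-approximate global minimum vertex cut with probability at least $1/2$, in time $m^{1+o(1)}/\varepsilon$~\cite{Quanrud}.
\item For fixed $s$, $t$, and $k$, report after each edge deletion whether $k$ edge-disjoint paths from $s$ to $t$ remain, deterministically in total time $m^{1+o(1)}$~\cite{Dual}.
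\end{enumerate}
\end{fact}
Parts (c) and (e) only improve our dependence on $k$. They could be replaced by part (b) and by the vertex cut algorithm of~\cite{FNSYY}. Part (f) is needed only in Section~\ref{sec:dec}.

\section{Out-components under edge deletions}\label{sec:detect}
In this section $H$ is a loopless digraph undergoing edge deletions. Every vertex has a fixed positive integer \emph{volume} $\vol(v)$ that is at least its initial degree. We fix a positive integer $\nu$ and let
\[
\lambda(S)=d^+(S)+\frac{\vol(S)}{2\nu}.
\]
This function is submodular, so its minimizers among the sets containing a given vertex are closed under intersection.

\begin{definition}
The \emph{out-component} $S_\nu(t)$ of a vertex $t$ is the unique minimal set that minimizes $\lambda$ among the sets containing $t$. The vertex $t$ is \emph{exposed} if $\lambda(S_\nu(t))<k$.
\end{definition}

The out-component changes over time, but an exposed vertex stays exposed. If $t$ is exposed, then $S_\nu(t)$ has fewer than $k$ outgoing edges and volume less than $2k\nu$. Conversely, if $t$ lies in a set with fewer than $k$ outgoing edges and volume at most $\nu$, then $\lambda(S_\nu(t))\le k-1/2$.

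We first show how to maintain potentials in an auxiliary network. We then use them to confine the out-components of exposed vertices and to detect such vertices.

\subsection{Maintaining potentials}
A \emph{network} is a loopless directed multigraph with a \emph{ground} vertex $z$. We call its edges \emph{arcs}. Each arc $e$ has a capacity $c_e\ge1$ and an offset $h_e\in\{0,1\}$. Every vertex $v\ne z$ has two \emph{anchors}, which are arcs $(v,z)$ and $(z,v)$ of capacity $1$ and offset $0$. Given potentials $y$ with $y_z=0$, we define for an arc $e=(a,b)$
\[
\Delta_e=y_a-y_b+h_e,\qquad x_e=c_e\Delta_e,
\]
and we call $(x_e)_+$ the \emph{cost} of $e$. A circulation $f$ with $0\le f\le c$ \emph{certifies} $y$ if
\begin{equation}\label{eq:cert}
(c_e-f_e)(\Delta_e)_+ + f_e(-\Delta_e)_+\le1\qquad\text{for every arc }e.
\end{equation}

We allow two kinds of updates. A \emph{deletion} removes an arc that is not an anchor. An \emph{expansion} creates a vertex $v$ with $y_v=0$, moves the ends of some arcs from $z$ to $v$, and adds arcs of offset $0$ between $v$ and $z$, including the anchors of $v$. An expansion changes no existing value $x_e$, and its new arcs have $x_e=0$.

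In the analysis, a deleted arc keeps forever the value $x_e$ that it had when it was deleted. Let $F$ be the total cost of all arcs, \emph{present or deleted}. We start from $y=0$ and denote the initial value of $F$ by $F_0$.

\begin{lemma}\label{l:pot}
Let $B\ge2^{13}$. Suppose that at most $5B$ arcs ever exist, and that $F_0$ and all capacities are at most $B^3$. There is a deterministic algorithm that, initially and after each update, changes $y$ in finitely many \emph{steps} and then comes to \emph{rest}. If $j$ denotes the number of steps made so far, the following hold.
\begin{enumerate}[(a)]
\item At rest, some circulation in the current network certifies $y$.
\item At all times $F+j/\Gamma\le F_0+45B\log B$, where $\Gamma=B^{o(1)}$ is a known parameter.
\item The time spent is $(B+j)B^{o(1)}$. Within this time the algorithm keeps an explicit set of \emph{high} vertices, which contains every $v$ with $y_v\ge1/2$ and no $v$ with $y_v<1/4$.
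\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi(x)=x_+-\frac12\ln(1+|x|)$. Then $\psi(0)=0$ and
\[
\psi'(x)=\begin{cases}\frac1{2(1+|x|)}&\text{if }x\le0,\\[2pt] 1-\frac1{2(1+|x|)}&\text{if }x\ge0,\end{cases}
\qquad\qquad \psi''(x)=\frac1{2(1+|x|)^2}.
\]
Let $\Psi=\sum_e\psi(x_e)$, summed over present and deleted arcs. Initially $\Psi\le F_0$, and updates do not change $\Psi$.

\emph{The algorithm.} We use Fact~\ref{f:ratio} with $\varepsilon=1/(16\alpha)$. For each present arc we store an estimate $\bar x_e$ of $x_e$ and put
\[
w_e=\frac{c_e}{1+|\bar x_e|},\qquad \bar f_e=c_e\psi'(\bar x_e).
\]
The data structure holds the arcs as undirected edges of weight $w_e$, and $g_v$ is the net outflow of $\bar f$ at $v$. Vertices that are not yet in use have $g_v=0$ and wait as leaves attached to $z$, which does not affect the minimum ratio. We take $y_v$ to be the change in the difference between the stored potentials of $v$ and $z$ since $v$ came into use.

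Whenever an arc is created, moved, or returned by a toggle, we set $\bar x_e=x_e$, reinsert its edge, and adjust $g$. This takes $O(1)$ operations, as does a deletion. By Fact~\ref{f:ratio}(c), it preserves the invariant
\begin{equation}\label{eq:approx}
|x_e-\bar x_e|\le\varepsilon(1+|\bar x_e|).
\end{equation}
While $\gamma/\omega\le-4\varepsilon$, we make a step by calling $\mathrm{Toggle}(\eta)$ with $\eta=\varepsilon/\omega$. Otherwise we are at rest.\footnote{We describe the algorithm in exact arithmetic. Rounding $\eta$ down to a power of two at most halves the guaranteed progress and keeps the potentials at $O(\log B)$ bits. The estimates below also leave room to round $w_e$ and $\bar f_e$ to precision $B^{-O(1)}$.}

\emph{Part (b).} Let $\delta_e$ be the change of $x_e$ in a step. Then
\[
\sum_e\frac{|\delta_e|}{1+|\bar x_e|}\le\eta\,w(\partial C)\le\varepsilon,
\qquad
\sum_e\psi'(\bar x_e)\delta_e=\eta\,g(C)\le-4\varepsilon^2.
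\]
By \eqref{eq:approx} and the first inequality, every $x$ between $x_e$ and $x_e+\delta_e$ is within distance $2\varepsilon(1+|\bar x_e|)$ of $\bar x_e$. Since $\varepsilon\le1/16$, we have $\psi''\le(1+|\bar x_e|)^{-2}$ within this distance. Hence $|\psi'(x)-\psi'(\bar x_e)|\le2\varepsilon/(1+|\bar x_e|)$, and the step changes $\Psi$ by at most $-4\varepsilon^2+2\varepsilon^2$. With $\Gamma=1/(2\varepsilon^2)$ we obtain $\Psi+j/\Gamma\le F_0$.

Let $R$ be the maximum of $1$ and all values $|x_e|$ that have occurred so far. At all times so far,
\begin{equation}\label{eq:F}
F+j/\Gamma\le F_0+\tfrac{5B}2\ln(1+R).
\end{equation}
Put $P=B^3$. Since $\ln(1+R)\le\sqrt R$, we get $F\le P+\frac12P\sqrt R$. The two anchors of $v$ together cost $|y_v|$, so $|y_v|\le F$. Every present arc therefore has $|x_e|\le P(2F+1)\le4P^2\sqrt R$. It follows that $R\le16P^4$, and so $\frac12\ln(1+R)\le9\log B$. Now \eqref{eq:F} gives (b), and (b) shows that the number of steps is finite. By induction on the steps, the bound on $R$ also keeps $w$ and $g$ in the range required by Fact~\ref{f:ratio}.

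\emph{Part (a).} At rest, every vertex set $C'$ satisfies $g(C')\ge-w(\partial C')/4$. Applying this to the complement gives $|g(C')|\le w(\partial C')/4$. By the max-flow min-cut theorem, there is a signed flow $d$ with $|d_e|\le w_e/4$ whose net outflow is $-g$. Thus $f=\bar f+d$ is a circulation. We have $0\le f\le c$ because $\min\{\bar f_e,c_e-\bar f_e\}=w_e/2$.

If $|x_e|\le1$, then \eqref{eq:cert} is immediate. If $x_e>1$, then \eqref{eq:approx} forces $\bar x_e>0$, and so $c_e-f_e\le3w_e/4$. The left side of \eqref{eq:cert} is then at most $\frac34x_e/(1+\bar x_e)\le\frac34(1+\varepsilon)\le1$. The case $x_e<-1$ is symmetric, with $f_e\le3w_e/4$.

\emph{Part (c).} Each arc is created, moved, and deleted at most once, so the time bound follows from Fact~\ref{f:ratio}. The anchor $e=(v,z)$ has $x_e=y_v$. We call $v$ high if $\bar x_e\ge3/8$ for this anchor. The two required properties follow from \eqref{eq:approx} and $\varepsilon\le1/16$.
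\end{proof}

\subsection{Confining and detecting out-components}
Let $T$ be a fixed nonempty set of \emph{terminals} of $H$, each of volume at most $\nu$. Let $W\subseteq V(H)$ be a set that grows over time. In the next two lemmas we assume that, for a given number $B$ and at all times,
\begin{equation}\label{eq:size}
T\subseteq W,\qquad \vol(W)\le B,\qquad 2^{13}k\nu|T|\le B.
\end{equation}
Given parameters $\rho$, $D$, and $\sigma$, we put $Q=2\nu\rho$ and form a network on $W\cup\{z\}$. Besides the anchors, it has the following arcs.
\begin{itemize}
\item Every edge of $H$ with an end in $W$ gives an arc of capacity $Q$. An end outside $W$ is replaced by $z$.
\item Every $v\in W$ has a \emph{drain} $(v,z)$ of capacity $D\vol(v)$.
\item Every $t\in T$ has a \emph{supply arc} $(z,t)$ of capacity $\sigma$.
\end{itemize}
Supply arcs have offset $1$ and all other arcs have offset $0$, so $F_0=\sigma|T|$. Deleting an edge of $H$ deletes its arc, if it has one. Adding a vertex to $W$ is an expansion. At most $5B$ arcs ever exist.

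The first lemma halves the volume of the region without losing the out-component of any exposed terminal.

\begin{lemma}\label{l:filter}
Assume \eqref{eq:size}. In deterministic total time $B^{1+o(1)}$ we can maintain a growing set $X$ with $T\subseteq X\subseteq W$ and $\vol(X)\le B/2$ such that, initially and after each update, every exposed $t\in T$ with $S_\nu(t)\subseteq W$ has $S_\nu(t)\subseteq X$.
\end{lemma}
\begin{proof}
Take $\rho=2880\lceil\log B\rceil$, $D=\rho/4$, and $\sigma=kQ$. All capacities and $F_0=2k\nu\rho|T|$ are at most $\rho B\le B^3$, so Lemma~\ref{l:pot} applies. We start with $X=T$. Whenever the algorithm is at rest and some high vertex $v$ is not in $X$, we add $v$ to $X$, delete its drain, and let the algorithm come to rest again. Since $F\ge0$, there are $O(\Gamma B\log B)$ steps in total, which gives the time bound.

\emph{The volume of $X$.} The drain of a vertex $v\in X\setminus T$ was deleted when $y_v\ge1/4$. It therefore contributes at least $\rho\vol(v)/16$ to $F$ forever. By Lemma~\ref{l:pot}(b),
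\[
\vol(X)\le\nu|T|+\frac{16}{\rho}\bigl(2k\nu\rho|T|+45B\log B\bigr)\le33k\nu|T|+\frac B4\le\frac B2.
\]

\emph{Containment.} Consider a moment of rest at which all high vertices are in $X$, and let $f$ certify $y$. Let $t\in T$ be exposed, with $S=S_\nu(t)\subseteq W$. We claim that every $Z\subseteq S$ satisfies
\begin{equation}\label{eq:stable}
e(S\setminus Z,Z)+k\cdot[t\in Z]\ \ge\ e(Z,V(H)\setminus S)+\frac{\vol(Z)}{2\nu}.
\end{equation}
If $t\notin Z$, this is the inequality $\lambda(S\setminus Z)\ge\lambda(S)$. If $t\in Z$, the right side is at most $\lambda(S)<k$.

Let $I(Z)$ consist of the arcs from $S\setminus Z$ to $Z$, together with the supply arc of $t$ if $t\in Z$. Let $K(Z)$ consist of the arcs from $Z$ to $S\setminus Z$. Multiplying \eqref{eq:stable} by $Q$ gives
\[
c(I(Z))\ge Q\,e(Z,V(H)\setminus S)+\rho\vol(Z).
\]
The drains and anchors that leave $Z$ have total capacity at most $(\rho/4+1)\vol(Z)\le\frac\rho2\vol(Z)$. As the flow into $Z$ equals the flow out of $Z$,
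\[
f(I(Z))\le Q\,e(Z,V(H)\setminus S)+\tfrac\rho2\vol(Z)+f(K(Z)).
\]
Subtracting, we get
\begin{equation}\label{eq:slack}
\tfrac\rho2\vol(Z)\le\sum_{e\in I(Z)}(c_e-f_e)+\sum_{e\in K(Z)}f_e.
\end{equation}

We apply this to $Z_\theta=\{v\in S:y_v<\theta\}$ for $\theta\in[1/2,1]$. An arc $e$ belongs to $I(Z_\theta)$ for a set of values $\theta$ of measure at most $(\Delta_e)_+$. For the supply arc this holds because $\Delta_e=1-y_t$. Likewise, $e$ belongs to $K(Z_\theta)$ for a set of measure at most $(-\Delta_e)_+$.

Now integrate \eqref{eq:slack} over an interval $[\theta,\theta']\subseteq[1/2,1]$ of length $8/\rho$. The left side gives at least $4\vol(Z_\theta)$. By \eqref{eq:cert}, each arc contributes at most $1$ to the right side. Only edges of $H$ with an end in $Z_{\theta'}$ contribute, and possibly the supply arc if $t\in Z_{\theta'}$. These are at most $2\vol(Z_{\theta'})$ arcs. Hence $\vol(Z_{\theta'})\ge2\vol(Z_\theta)$.

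The interval $[1/2,1]$ consists of $\rho/16>\log B$ such intervals, and $\vol(Z_1)\le B$. Therefore $Z_{1/2}$ is empty. All vertices of $S$ are high, and so they lie in $X$.
\end{proof}

For a single terminal we can afford much larger capacities, because we may stop as soon as $F$ falls below its initial value.

\begin{lemma}\label{l:alarm}
Assume \eqref{eq:size} with $T=\{t\}$. There is a deterministic algorithm with total time $B^{1+o(1)}$ that raises an alarm only if $t$ is exposed, and that raises it at the latest when some $S\subseteq W$ with $t\in S$ has $\lambda(S)\le k-1/2$.
\end{lemma}
\begin{proof}
Take $\rho=D=B^2$ and $\sigma=(k-1/4)Q$. All capacities and $F_0=\sigma$ are at most $B^3$. We run Lemma~\ref{l:pot} and never delete a drain. We raise the alarm and halt if $t$ is high at rest, or if the number of steps exceeds $45\Gamma B\log B$. The time bound follows. Note that the arcs leaving a set $S\subseteq W$, other than anchors, have total capacity $Q\lambda(S)$.

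Suppose that $t$ is not exposed, and let $p=\min\{1,(y_t)_+\}$. For $0<\theta<p$, the set $Y_\theta=\{v\in W:y_v>\theta\}$ contains $t$, so $\lambda(Y_\theta)\ge k$. Thus
\[
F\ge\sigma(1-p)+\int_0^pQ\lambda(Y_\theta)\,d\theta\ge F_0+\frac{Qp}4.
\]
By Lemma~\ref{l:pot}(b), the step limit is not exceeded, and $p\le180B\log B/Q\le90(\log B)/B<1/4$. So $t$ is not high, and there is no alarm.

Suppose now that $t\in S\subseteq W$ and $\lambda(S)\le k-1/2$, and that the algorithm comes to rest. In a certifying circulation, the flow on the supply arc is at most the capacity leaving $S$. This capacity is at most $Q\lambda(S)+|S|\le\sigma-Q/4+B\le\sigma-2$. Then \eqref{eq:cert} gives $(1-y_t)_+\le1/2$, so $t$ is high.
\end{proof}

We combine the two lemmas along a binary tree of terminal sets, as in static shrink-wrapping~\cite{Quanrud}. We call the resulting data structure a \emph{detector}.

\begin{lemma}\label{l:detector}
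Let $M=\vol(V(H))$, and let $T$ be a set of vertices, each of volume at most $\nu$. There is a deterministic data structure that processes any sequence of edge deletions in total time $(M+k\nu|T|)^{1+o(1)}$ and raises alarms for terminals in $T$, with the following guarantees.
\begin{enumerate}[(a)]
\item If $t\in T$ lies in a set $S$ with $d^+(S)<k$ and $\vol(S)\le\nu$, then the alarm for $t$ has been raised.
\item If the alarm for $t$ has been raised, then $t$ is exposed. Its current out-component can be computed in time $(k\nu)^{1+o(1)}$, without changing the state of the data structure.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $T\neq\emptyset$. Let $B_i=2^{13+i}k\nu$, and let $r\ge0$ be the least integer with $2^r\ge|T|$ and $B_r\ge M$. Then $B_r=O(M+k\nu|T|)$. Order the terminals, and for $0\le i\le r$ cut them into $\lceil|T|/2^i\rceil$ consecutive blocks of size $2^i$, where the last block may be smaller. These blocks are the nodes at height $i$ of a binary tree.

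Each block at height $i$ is given a growing set $W$ that satisfies \eqref{eq:size} with $B=B_i$. At the root, $W=V(H)$. A block at height $i>0$ runs Lemma~\ref{l:filter}, and its set $X$ serves as the set $W$ of its children. This is valid because $B_i/2=B_{i-1}$. A leaf runs Lemma~\ref{l:alarm}.

Each edge of $H$ keeps a list of the networks that contain it. We pass a deletion to these networks only, and then propagate the additions to the sets $X$ from top to bottom. Up to a logarithmic factor, this work is proportional to the volumes of the sets $W$. The values $B$ at any one height sum to at most $2^{13}k\nu|T|+B_r$, which gives the total time.

By induction from the root, after each update the out-component of an exposed terminal is contained in the set $W$ of its leaf. In the situation of (a) we have $\lambda(S_\nu(t))\le k-1/2$, so Lemma~\ref{l:alarm} gives (a). It also gives the first claim of (b).

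To compute $S_\nu(t)$, take the set $W$ of the leaf of $t$, which has volume $O(k\nu)$, and contract its complement into a sink. Give the edges capacity $2\nu$, and join each $v\in W$ to the sink with capacity $\vol(v)$. Then $S_\nu(t)$ is the minimal source side of a minimum cut between $t$ and the sink. We find it by Fact~\ref{f:cuts}(a).
\end{proof}

\section{Maximal $k$-edge-connected subgraphs of a digraph}\label{sec:edge}
We first give a procedure that removes pieces from a graph until the rest is $k$-edge-connected or trivial. We then apply it recursively to the pieces.

\subsection{Peeling off weak sets}
Let $G=(V,E)$ have $m\ge k$ edges and no isolated vertices. Let $\vol(v)$ be the degree of $v$ in $G$, so that $\vol(V)=2m$. These volumes stay fixed while we shrink a set $U$, which is initially $V$. In this section a graph is \emph{trivial} if it has at most one vertex.

\begin{definition}
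A nonempty set $L\subseteq U$ is \emph{out-weak} if $e(L,U\setminus L)<k$, and \emph{in-weak} if $e(U\setminus L,L)<k$. In both cases its \emph{piece} is $G[L]$.
\end{definition}

The detectors see $G[U]$ through an auxiliary graph. We state its properties in a form that we can reuse for vertex connectivity. A \emph{model of stretch $\tau\ge1$} is a digraph $H$ with $V\subseteq V(H)$ that is determined by $G$ and the current graph $G[U]$, and that loses edges as $G[U]$ shrinks. It carries volumes as in Section~\ref{sec:detect}, which extend those of $V$ and sum to $O(m)$. It must satisfy two conditions.
\begin{enumerate}[(M1)]
\item Every out-weak set $L$ is contained in some $S\subseteq V(H)$ with $d_H^+(S)<k$ and $\vol(S)\le\tau\vol(L)$.
\item If $d_H^+(S)<k$ and $S\cap U\ne\emptyset$, then $S\cap U$ is out-weak.
\end{enumerate}
For edge connectivity, $H=(V,E(G[U]))$ is a model of stretch $1$. A second model, built from the reverse of $G$, serves for in-weak sets.

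A \emph{scale} is a power of two $\nu$ with $1\le\nu\le m/(8k)$. Let $J=\lceil\log 2m\rceil$. For each \emph{tier} $j\in\{1,\dots,J\}$ and each scale $\nu$, we form a set $T_{j,\nu}$. It contains each $v\in V$ with $\vol(v)\le\nu$ independently with probability
\[
\min\{1,\ 36\tau\ln m\cdot\vol(v)/\nu\}.
\]
We run a detector with parameter $\nu$ and terminals $T_{j,\nu}$ on each of the two models.

When the detectors are silent, we call a routine \textsf{GlobalCut}. It either declares $G[U]$ to be $k$-edge-connected, or returns the two sides of a cut with fewer than $k$ edges. One side is then out-weak and the other is in-weak. The routine first tests strong connectivity and then runs Fact~\ref{f:cuts}(c) $\lceil\log m\rceil$ times. If no cut with fewer than $k$ edges has been found, it runs Fact~\ref{f:cuts}(b). Its answer is therefore always correct.

\begin{algorithm}[t]
\DontPrintSemicolon
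\KwIn{A digraph $G=(V,E)$}
\KwOut{A list of pieces; in addition, at most one subgraph is reported}
$U\gets V$; sample the sets $T_{j,\nu}$ and start their detectors\;
\While{$G[U]$ is not trivial}{
  \eIf{some detector has raised an alarm for a terminal in $U$}{
    Choose such a detector of lowest tier and such a terminal $t$, breaking ties by a fixed order\;
    $L\gets S_\nu(t)\cap U$, for the scale and the model of this detector\;
  }{
    Call \textsf{GlobalCut} on $G[U]$\;
    \lIf{it finds no cut}{report $G[U]$ and \Return the list}
    $L\gets$ the returned weak set whose piece has fewer edges\;
  }
  Append the piece of $L$ to the list\;
  $U\gets U\setminus L$; update the models and all detectors\;
}
\Return the list\;
\caption{\textsf{Peel}$(G)$}\label{alg:peel}
\end{algorithm}

Algorithm~\ref{alg:peel} shows the procedure. By Lemma~\ref{l:detector}(b) and (M2), a set $L$ obtained from a detector is weak, and
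\begin{equation}\label{eq:piece}
\vol(L)<2k\nu\le m/4.
\end{equation}
The next lemma deals with the dependence between the samples and the removed sets. It holds for any model and any implementation of \textsf{GlobalCut} that returns only weak sets.

\begin{lemma}\label{l:tiers}
The expected number of calls to \textsf{GlobalCut} in \textsf{Peel} is $O(k\tau)$.
\end{lemma}
\begin{proof}
Call a nonempty set $L\subseteq V$ \emph{small} if $\vol(L)\le m/(16k\tau)$. The removed sets are disjoint, so at most $32k\tau$ of them are not small. For a small set $L$, let $\nu(L)$ be the least power of two that is at least $\tau\vol(L)$. It is a scale, since $\nu(L)<2\tau\vol(L)$. We say that tier $j$ \emph{misses} $L$ if $L$ is small and $L\cap T_{j,\nu(L)}=\emptyset$. For a fixed small set this has probability at most
\begin{equation}\label{eq:miss}
\exp\bigl(-36\tau\ln m\cdot\vol(L)/\nu(L)\bigr)\le m^{-18}.
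\end{equation}
For fixed disjoint sets these events are independent.

The \emph{tier of a removal} is the tier of the chosen detector, or $J+1$ if the set came from \textsf{GlobalCut}. Let $q_j$ be the number of removals of tier at least $j$. If a removal of tier greater than $j$ removes a small set $L$, then tier $j$ misses $L$. Indeed, by (M1) and Lemma~\ref{l:detector}(a), any terminal in $L\cap T_{j,\nu(L)}$ would have raised its alarm.

Fix $j\le J$. Condition on the samples of the tiers below $j$ and on the random bits of \textsf{GlobalCut}. Give each removal of tier at least $j$ a \emph{label}, which is either the word ``global'' or the triple of the model, the scale $\nu$, and the terminal $t$. There are at most $4m^2+1\le m^5$ possible labels.

Any sequence of labels can be \emph{replayed} as follows. We run only the detectors of the tiers below $j$. While one of them has an alarm for a terminal in $U$, we act as \textsf{Peel} does. Otherwise we read the next label, and accordingly remove $S_\nu(t)\cap U$ or the set obtained from \textsf{GlobalCut}. We discard the sequence if a label cannot be executed, for instance because $t\notin U$.

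The detectors are deterministic, and $S_\nu(t)$ depends only on the current model. Hence the replay does not use the samples of tier $j$ or higher. A sequence of $q$ labels that is not discarded thus determines $q$ disjoint sets, one per label, which do not depend on the samples of tier $j$. For the sequence produced by the actual run, these are exactly the sets of its removals of tier at least $j$.

By \eqref{eq:miss}, the probability that there is a nonempty sequence for which tier $j$ misses at least half of the sets is at most
\[
\sum_{q\ge1}m^{5q}\,2^q\,m^{-18q/2}\le\sum_{q\ge1}m^{-3q}\le2m^{-3}.
\]
So with probability at least $1-2J/m^3$ we have $q_{j+1}\le q_j/2+32k\tau$ for all $j\le J$. Since $q_1\le2m$, this gives $q_{J+1}\le1+64k\tau$. In the remaining case $q_{J+1}\le2m$. The number of calls is at most $q_{J+1}+1$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:peeltime}
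For $\tau=O(\log m)$, the expected time that \textsf{Peel} spends on detectors and out-components is $k\,m^{1+o(1)}$. For edge connectivity, the same bound holds for the whole procedure.
\end{lemma}
\begin{proof}
There are $O(\log^2m)$ detectors. A terminal leaves $U$ as soon as its out-component has been computed, so this happens at most once per terminal. By Lemma~\ref{l:detector}, a detector and its queries therefore take time $(m+k\nu|T_{j,\nu}|)\,m^{o(1)}$, whatever the deletion sequence is. The expectation of $\nu|T_{j,\nu}|$ is $O(\tau m\log m)$. This proves the first claim.

By Lemma~\ref{l:tiers}, there are $O(k)$ calls to \textsf{GlobalCut} in expectation. Apart from Fact~\ref{f:cuts}(b), each takes time $m^{1+o(1)}$. Fact~\ref{f:cuts}(b) is used in at most one call in which no cut exists, and with probability at most $1/m$ in each of the at most $2m$ other calls. Its expected total cost is $O(km\log m)$.
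\end{proof}

\subsection{Computing the $k$-edge-connected subgraphs}
To \emph{trim} a graph, we repeatedly delete a vertex of in-degree or out-degree less than $k$. This takes linear time and deletes no vertex of a $k$-edge- or $k$-vertex-connected subgraph. A trimmed graph has $m\ge kn$.

Our algorithm trims $G$. If anything remains, it runs \textsf{Peel} and recurses, with fresh randomness, on every nontrivial piece.

\begin{lemma}
The algorithm runs in expected time $k\,m^{1+o(1)}$.
\end{lemma}
\begin{proof}
The pieces of one call are vertex-disjoint. Each has at most half of the edges, either by \eqref{eq:piece} or because it is the smaller side of a cut. The recursion thus has depth $O(\log m)$, and the graphs at any one depth have at most $m$ edges in total. Now apply Lemma~\ref{l:peeltime}.
\end{proof}

\begin{lemma}\label{l:edgecorrect}
The algorithm reports exactly the maximal $k$-edge-connected subgraphs of $G$.
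\end{lemma}
\begin{proof}
The reported subgraphs are vertex-disjoint, and they are $k$-edge-connected because \textsf{GlobalCut} is always correct. Let $G[C]$ be $k$-edge-connected with $C\subseteq U$. A weak set contains all of $C$ or none of it, since otherwise it would induce a cut of $G[C]$ with fewer than $k$ edges. So $C$ is never divided, and it ends up inside a reported subgraph. Hence every maximal $k$-edge-connected subgraph is reported, and by disjointness nothing else is.
\end{proof}

Together, the two lemmas give our first main result.

\begin{theorem}\label{th:edge}
For every $k\ge2$, a Las Vegas algorithm computes the maximal $k$-edge-connected subgraphs of a digraph in expected time $k\,m^{1+o(1)}$. In particular, the maximal $2$-edge-connected subgraphs can be computed in expected time $m^{1+o(1)}$.
\end{theorem}

The theorem also covers undirected graphs, if we replace each edge by two opposite edges.

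\section{Maximal $k$-vertex-connected subgraphs of a digraph}\label{sec:vertex}
We use \textsf{Peel} again, with new definitions of weak sets and pieces. In this section graphs have no parallel edges, and a graph is \emph{trivial} if it has at most $k$ vertices.

\subsection{Weak sets for vertex cuts}
For $L\subseteq U$, let $N^+(L)$ be the set of vertices of $U\setminus L$ that have an edge from $L$.

\begin{definition}
A nonempty set $L\subseteq U$ is \emph{out-weak} if $|N^+(L)|<k$. Its \emph{piece} is $G[L\cup N^+(L)]$. \emph{In-weak} sets and their pieces are defined in the same way with the edges reversed.
\end{definition}

The usual splitting of each vertex into two does not give a model of small stretch, because the vertices of $N^+(L)$ may have large in-degree. We therefore collect the incoming edges in a tree.

\begin{lemma}\label{l:model}
Every trimmed graph has a model of stretch $\tau=3\lceil\log m\rceil+4$.
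\end{lemma}
\begin{proof}
For each $v\in V$, build a balanced binary tree that is directed towards its root and has one leaf for each edge entering $v$. Add an edge from the root to $v$. For each edge $(u,v)$ of the current graph $G[U]$, add an edge from $u$ to the corresponding leaf. Tree vertices get volume $3$. All volumes are at least the degrees in this graph $H$, and they sum to at most $8m$.

For (M1), let $S$ consist of $L$ and the leaf-to-root paths of all edges of $G[U]$ with tail in $L$. There are at most $\vol(L)$ such paths, each with at most $\lceil\log m\rceil+1$ vertices, so $\vol(S)\le\tau\vol(L)$. The only edges leaving $S$ lead from a root to a vertex of $N^+(L)$. Hence $d_H^+(S)=|N^+(L)|<k$.

For (M2), let $L=S\cap U$ and $v\in N^+(L)$. Then $v\notin S$, and $H$ has a path from a vertex of $L$ through the tree of $v$ to $v$. This path contains an edge leaving $S$. The paths for different vertices $v$ are edge-disjoint, so $|N^+(L)|\le d_H^+(S)<k$.
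\end{proof}

A nontrivial graph $G[U]$ fails to be $k$-vertex-connected exactly if $U$ has a partition $(L,Z,R)$ with $L,R\ne\emptyset$, $|Z|<k$, and no edge from $L$ to $R$. In this case $L$ is out-weak and $R$ is in-weak. Given the vertex cut $Z$, we obtain $L$ and $R$ from the strongly connected components of $G[U\setminus Z]$.

The routine \textsf{GlobalCut} now looks for such a partition, after testing strong connectivity. For $k=2$ it uses Fact~\ref{f:cuts}(d) and is always correct. For $k>2$ it uses Fact~\ref{f:cuts}(e) with $\varepsilon=1/k$, which suffices because $(1+1/k)(k-1)<k$. It makes $O(\log m_0)$ attempts, where $m_0$ is the number of edges of the original input, and checks each cut. Its only possible error is to overlook a cut. This has probability at most $m_0^{-c}$, for any desired constant $c$.

\subsection{Computing the $k$-vertex-connected subgraphs}
The algorithm trims its graph and stops if nothing remains. If at least $4k^2$ edges remain, it runs \textsf{Peel} and recurses on the nontrivial pieces. Otherwise it makes a \emph{direct call} to \textsf{GlobalCut}, and either reports the graph or recurses on $G[L\cup Z]$ and $G[R\cup Z]$.

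Both kinds of progress \emph{split} a vertex set $U$ into two sets $U_1$ and $U_2$ with $U_1\cup U_2=U$ and $|U_1\cap U_2|<k$. In \textsf{Peel}, these are $U\setminus L$ and the vertex set of the piece of $L$. In every split, one of the two directions between $U_1\setminus U_2$ and $U_2\setminus U_1$ has no edges.

\begin{lemma}\label{l:vertextime}
The algorithm makes at most $2n$ calls to \textsf{GlobalCut} and runs in expected time $k^3m^{1+o(1)}$.
\end{lemma}
\begin{proof}
We may assume that the input is trimmed, so that $n\le m/k$. Define the \emph{surplus} of a set $U$ as $(|U|-k)_+$. No split increases the total surplus. If both parts are nontrivial, their surpluses sum to $|U|+|U_1\cap U_2|-2k<|U|-k$. Otherwise at most one part has a positive surplus, and it is a subset of $U$. This also shows that a split of a nontrivial set into two proper subsets decreases the total surplus.

Consequently, there are at most $n$ nontrivial graphs at any depth of the recursion, and at most $n$ graphs are reported. Every call to \textsf{GlobalCut} leads to a report or to a split into proper subsets, so there are at most $2n$ calls. A direct call takes time $k^3m^{o(1)}$. All direct calls together thus take time $k^2m^{1+o(1)}$.

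Now consider \textsf{Peel} on a graph with $m'\ge4k^2$ edges. A piece obtained from a detector has at most $m'/4+k^2$ edges, by \eqref{eq:piece}. The two candidate pieces of a global cut share fewer than $k^2$ edges, so the smaller one has at most $(m'+k^2)/2$ edges. Both bounds are at most $3m'/4$. Hence \textsf{Peel} is used only at depth $O(\log m)$.

In the piece of $L$, all but at most $k^2$ edges have an end in $L$, and such edges disappear from $G[U]$. The total number of edges in nontrivial pieces therefore grows by at most $k^2n\le km$ from one depth to the next. So all inputs of \textsf{Peel} together have $O(km\log^2m)$ edges.

By Lemmas~\ref{l:tiers}, \ref{l:peeltime}, and~\ref{l:model}, an input with $m'$ edges needs expected time $km'm^{o(1)}$ for the detectors and $O(k\log m)\cdot km'm^{o(1)}$ for \textsf{GlobalCut}. Each of its at most $m'/k$ pieces is built by scanning the edges at $L$ and testing at most $k^2$ pairs of neighbors, which is within the same bound. Summing over all inputs gives $k^3m^{1+o(1)}$.
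\end{proof}

\begin{lemma}
If \textsf{GlobalCut} makes no error, the algorithm reports exactly the maximal $k$-vertex-connected subgraphs of $G$, each of them once.
\end{lemma}
\begin{proof}
Every reported graph is $k$-vertex-connected. Let $G[C]$ be $k$-vertex-connected, and consider a split of a set $U\supseteq C$. The graph $G[C\setminus(U_1\cap U_2)]$ is strongly connected, so it cannot meet both $U_1\setminus U_2$ and $U_2\setminus U_1$. Thus $C\subseteq U_1$ or $C\subseteq U_2$. It follows that $C$ ends up inside a reported graph, and so all maximal subgraphs are reported.

Any two reported graphs descend from different parts of some split, and hence share fewer than $k$ vertices. Each of them has more than $k$ vertices, so neither contains the other. Therefore nothing else is reported, and nothing is reported twice.
\end{proof}

A union bound over the calls to \textsf{GlobalCut} now gives our second main result.

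\begin{theorem}\label{th:vertex}
A Las Vegas algorithm computes the maximal $2$-vertex-connected subgraphs of a digraph in expected time $m^{1+o(1)}$. For every $k\ge3$, the maximal $k$-vertex-connected subgraphs can be computed with high probability in expected time $k^3m^{1+o(1)}$.
\end{theorem}

\section{$k$-edge-connected subgraphs under edge deletions}\label{sec:dec}
We return to the definitions of Section~\ref{sec:edge}. The input now has $m_0$ edges and undergoes a sequence of deletions that is fixed in advance but revealed online. The detectors already support deletions. What remains is to avoid a call to \textsf{GlobalCut} after each deletion that leaves $G[U]$ $k$-edge-connected.

We turn each call of \textsf{Peel} into a persistent \emph{instance}. Its parameter $m$, its volumes, and its samples are determined by the trimmed graph on which it is created. A deleted edge is passed to the instance whose set $U$ contains both of its ends, if there is one. On creation and after each deletion, the instance executes iterations of \textsf{Peel} for as long as $\vol(U)>m$ and $G[U]$ is not $k$-edge-connected. Every nontrivial piece is trimmed and starts a new instance. Once $\vol(U)\le m$, the graph $G[U]$ has at most $m/2$ edges. It then becomes a piece as well, and the instance ends.

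Assume first that an oracle tells us whether $G[U]$ is $k$-edge-connected. We call the resulting execution the \emph{ideal run}.

\begin{lemma}\label{l:ideal}
In the ideal run, after each deletion the sets $U$ of the active instances induce exactly the maximal $k$-edge-connected subgraphs. The expected total time is $k\,m_0^{1+o(1)}$.
\end{lemma}
\begin{proof}
A vertex set that induces a $k$-edge-connected subgraph now also did so at all earlier times. Hence the proof of Lemma~\ref{l:edgecorrect} applies.

The initial graph of an instance and the later deletions are independent of its own random bits. We condition on them. The replay in Lemma~\ref{l:tiers} can then process the next deletion whenever $G[U]$ is $k$-edge-connected, and it still reproduces the run from its labels. So Lemmas~\ref{l:tiers} and~\ref{l:peeltime} hold for each instance. As before, the pieces of an instance are disjoint and have at most half of its edges. The time bound follows.
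\end{proof}

\begin{lemma}\label{l:oracle}
The oracle of an instance can be implemented in expected total time $k\,m^{1+o(1)}\log m_0$. If the evolution of $G[U]$ is independent of the random bits of the implementation, each answer is wrong with probability at most $m_0^{-c}$, for any desired constant $c$.
\end{lemma}
\begin{proof}
We sample one more tier and run its detectors. We also sample $128k$ ordered pairs $(s,t)$, choosing each vertex independently with probability proportional to its volume. For each pair with $s\ne t$ we run Fact~\ref{f:cuts}(f) on $(V,E(G[U]))$. We answer ``not $k$-edge-connected'' if the new tier has an alarm for a terminal in $U$, or if some pair inside $U$ has fewer than $k$ edge-disjoint paths.

This answer is always correct. For a pair this is clear. An alarm yields a weak set, which is a proper subset of $U$ by \eqref{eq:piece}, since the oracle is asked only when $\vol(U)>m$.

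Conversely, fix a partition $(L,R)$ of $U$ into nonempty sets with $e(L,R)<k$. If one side is small, then by \eqref{eq:miss} there is an alarm in $U$ with probability at least $1/2$. Otherwise both sides have volume more than $m/(16k)$, and one has volume more than $m/2$. A random pair then lies in $L\times R$ with probability at least $1/(128k)$, so some pair does with probability at least $1/2$. We run $O(\log m_0)$ independent copies of this test and answer ``not $k$-edge-connected'' if any copy does. The time bound follows from Lemma~\ref{l:peeltime} and Fact~\ref{f:cuts}(f).
\end{proof}

The ideal run asks polynomially many questions, and they do not depend on the random bits used in Lemma~\ref{l:oracle}. With high probability all of them are answered correctly, and then the actual run equals the ideal run. Every run takes polynomial time, so for a large enough $c$ the other runs do not affect the bound on the expected time. Finally, each vertex can store the active instance that contains it. We obtain the following theorem.

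\begin{theorem}\label{th:dec}
For every $k\ge2$ and every fixed sequence of edge deletions in a digraph with initially $m$ edges, the maximal $k$-edge-connected subgraphs can be maintained online, correctly with high probability, in expected total time $k\,m^{1+o(1)}$. Whether two vertices lie in the same such subgraph can be tested in constant time.
\end{theorem}

\end{document}
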